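\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large\textbf{On the localization length for Schr\"odinger operators with weak potentials and arbitrary dependence}}

\bigskip

\textbf{Abstract}
\end{center}

We prove that, in any dimension and for every potential on $\Z^d$ bounded by $\lambda$, most eigenfunctions of the discrete Schr\"odinger operator have localization length at least of order $\lambda^{-2}$. In dimension $d\geq2$, bounds on this scale were known for random potentials with independent values. We assume no randomness, mixing or arithmetic condition, no logarithmic factor is lost, and the order $\lambda^{-2}$ is optimal. For every stationary potential we also obtain ballistic transport up to the kinetic time $\lambda^{-2}$.

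The proof rests on an inequality for matrices. It bounds, with the best constant, the departure from normality that a Hermitian perturbation creates in the presence of an imaginary magnetic flux. It implies that the squared Hilbert--Schmidt norm of the change of velocity grows at most linearly in time, as Fermi's golden rule predicts, whatever the potential is. A version on $\R^d$ is also given.

\section{Introduction and the main results}

A quantum particle in a disordered potential of small size $\lambda$ is expected to move freely during a time of order $\lambda^{-2}$, called the kinetic time. Its eigenfunctions should therefore extend over distances at least of that order. For independent potentials this has been studied at length. Schlag, Shubin and Wolff (2002) showed that most eigenfunctions have localization length at least of order $\lambda^{-2}$ if $d=1$ and $\lambda^{-2+\varepsilon}$ if $d=2$. Chen (2005) obtained $\lambda^{-2}/\log(1/\lambda)$ for $d=3$, building on the derivation of the Boltzmann equation by Spohn (1977) and Erd\H{o}s and Yau (2000). Black, Drogin and Hern\'andez (2025a) treated all $d\geq2$ up to logarithms. Results beyond the kinetic scale are due to Erd\H{o}s \textit{et al.} (2007) and Black \textit{et al.} (2025b), and a recent preprint of OpenAI (2026) obtains absolutely continuous spectrum for independent uniform potentials when $d\geq3$.

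In all these works the cancellations come from the randomness. For certain quasi-periodic potentials they come instead from arithmetic conditions, see Duerinckx \textit{et al.} (2021) and Karpeshina \textit{et al.} (2021). For a general bounded potential, Duhamel's formula gives only the scale $\lambda^{-1}$. In dimension one the trace formulas used by Deift and Killip (1999) and Killip and Simon (2003) do better, since they control energy averages of transfer matrices by the sum of the squares of the potential. In dimension $d\geq 2$, the trace inequalities of Laptev \textit{et al.} (2005) concern decaying potentials, and we know of no bound better than $\lambda^{-1}$ for arbitrary potentials, or even for arbitrary ergodic ones. This leaves the question whether the kinetic scale needs any hypothesis on the potential besides its size.

In Theorem \ref{main} we show that it does not. The proportion of eigenfunctions localized at scale $\ell$ is $O(\lambda^2\ell)$ away from $d+1$ critical energies, and it tends to zero with $\lambda^2\ell$ over the whole spectrum. The potential enters only through a truncated second moment. For independent potentials in $d\geq2$, the results quoted above go beyond $\lambda^{-2}$. For general potentials this is impossible, as we show in Section \ref{secex}.

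The propagator need not remain close to the free one after time $\lambda^{-1}$, so we follow the velocity instead. We add an imaginary flux, as did Hatano and Nelson (1996), and we apply the sub-mean value inequality to a determinant, in the manner of Herman (1983). Molinari (2009) related localization lengths to non-Hermitian spectra through Jensen's formula in the flux. The closest earlier work is that of Denisov (2009), who proved trace inequalities for evolutions generated by $kB+W(t)$, on average over the coupling constant $k$. Our inequality, Theorem \ref{thdep}, is averaged over a flux. That average disappears by gauge invariance, and we get a statement about one fixed operator.

We now fix the notation. For an operator $A$, $\|A\|$ is the operator norm, $\|A\|_2$ is the Hilbert--Schmidt norm, $\re A=(A+A^*)/2$ and $\im A=(A-A^*)/(2\ii)$. We write $\Av$ for the mean over $\theta\in[-\pi,\pi]$, and $a\ll b$ if $a\leq Cb$ with $C$ depending only on $d$. On $\ell^2(\Z^d)$, $d\geq1$, with canonical basis $(\delta_x)$, let $S_j\psi(x)=\psi(x+e_j)$ and $X_j\psi(x)=x_j\psi(x)$. For a potential $V:\Z^d\to\R$ set
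\[
\Delta=\sum_{j=1}^d(S_j+S_j^*),\qquad H=\Delta+V,\qquad v_j=\ii[H,X_j]=\ii(S_j-S_j^*),
\]
and $A(t)=e^{\ii tH}Ae^{-\ii tH}$. Under the Fourier transform $\widehat\psi(p)=\sum_x\psi(x)e^{-\ii p\cdot x}$, the operators $\Delta$ and $v_j$ become $e(p)=2\sum_j\cos p_j$ and $-2\sin p_j$. The critical values of $e$ form the set $\mathcal C=\{-2d,-2d+4,\dots,2d\}$.

Let $\Lambda\subset\Z^d$ be finite and nonempty, and let $\partial\Lambda$ be the set of endpoints of the edges joining $\Lambda$ to its complement. Denote by $H_\Lambda$ the operator $\one_\Lambda H\one_\Lambda$ on $\ell^2(\Lambda)$, and put
\[
\sigma_\Lambda^2=\frac1{|\Lambda|}\sum_{x\in\Lambda}\min(V(x)^2,1)+\frac{|\partial\Lambda|}{|\Lambda|}\,.
\]
We measure the localization of a unit vector $\psi$ at scale $\ell$ by
\[
m_\ell(\psi)=\max_{y\in\Z^d}\ \sum_{|x-y|_\infty\leq\ell}|\psi(x)|^2 .
\]

\begin{theorem}\label{main}
Let $V$ be any real potential. Let $(\psi_n)$ be any orthonormal basis of eigenfunctions of $H_\Lambda$, with eigenvalues $(E_n)$. Then, for all $\ell\geq1$ and all $\gamma,\kappa\in(0,1]$,
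\begin{equation}\label{bulk}
\frac1{|\Lambda|}\#\{n:\ m_\ell(\psi_n)\geq\gamma,\ \dist(E_n,\mathcal C)\geq\kappa\}\ll(\kappa\gamma)^{-3}\,\sigma_\Lambda^2\,\ell\,.
\end{equation}
With no restriction on the energy,
\begin{equation}\label{all}
\frac1{|\Lambda|}\#\{n:\ m_\ell(\psi_n)\geq\gamma\}\ll\big(\gamma^{-3}\sigma_\Lambda^2\,\ell\big)^{1/7}.
\end{equation}
\end{theorem}

\begin{remark}\label{remcube}
If $|V|\leq\lambda$ and $\Lambda$ is a cube of side at least $\lambda^{-2}$, then $\sigma_\Lambda^2\ll\lambda^2$. So for each $\gamma>0$ there is $c=c(d,\gamma)>0$ with the following property. For $\lambda^2\leq c$, all but a proportion $\gamma$ of the eigenfunctions have mass less than $\gamma$ in every cube of side $c\lambda^{-2}$.
\end{remark}

Theorem \ref{main} is a consequence of the following dynamical estimate. Duhamel's formula would give $t^2$ in place of $|t|$.

\begin{theorem}\label{velocity}
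For every real $V\in\ell^2(\Z^d)$ and every $t\in\R$,
\begin{equation}\label{vel1}
\sum_{j=1}^d\|v_j(t)-v_j\|_2^2\leq32\,d\,|t|\sum_xV(x)^2 ,
\end{equation}
and
\begin{equation}\label{vel2}
\sum_{j=1}^d\|v_j(t)-v_j\|_2^2\ll(1+|t|)\sum_x\min(V(x)^2,1)\,.
\end{equation}
\end{theorem}

For a stationary potential this gives ballistic transport from a fixed initial state.

\begin{corollary}\label{stat}
Let $(V(x))_{x\in\Z^d}$ be any stationary real random field and let $\sigma^2=\E\min(V(0)^2,1)$. For every nonrandom, finitely supported $\varphi$ and every $t\geq1$,
\begin{equation}\label{ball}
\E\sum_{j=1}^d\Big\|\frac{X_j(t)-X_j}{t}\,\varphi-v_j\varphi\Big\|^2\ll\sigma^2t\,\sup|\widehat\varphi|^2 .
\end{equation}
In particular,
\[
\Big(\E\sum_x|x|^2\,|(e^{-\ii tH}\delta_0)(x)|^2\Big)^{1/2}=\sqrt{2d}\;t\,\big(1+O(\sigma\sqrt t)\big),
\]
where the implied constant depends only on $d$.
\end{corollary}

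\section{Some technical results for perturbations of normal operators}

The results of this section do not involve the lattice. Following Henrici (1962), the departure from normality of a square matrix $M$ with eigenvalues $z_1,\dots,z_n$ is defined by
\[
\dep(M)^2=\|M\|_2^2-\sum_{k=1}^n|z_k|^2 .
\]

\begin{theorem}\label{thdep}
Let $T$ be a normal matrix and $W$ a Hermitian matrix of the same order. For $r>1$ set
\[
M_\theta=re^{\ii\theta}T+r^{-1}e^{-\ii\theta}T^*+W .
\]
Then
\begin{equation}\label{depineq}
\Av\dep(M_\theta)^2\leq(1-r^{-2})\,\|W\|_2^2\,.
\end{equation}
\end{theorem}

\begin{remark}
The constant cannot be lowered. Take $T=\mathrm{diag}(1,-1)$, and let $W$ have zero diagonal and off-diagonal entries $\varepsilon$. With $u=re^{\ii\theta}+r^{-1}e^{-\ii\theta}$,
\[
\dep(M_\theta)^2=2|u|^2+2\varepsilon^2-2|u^2+\varepsilon^2|=4\varepsilon^2(\im u)^2/|u|^2+O(\varepsilon^4),
\]
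and the mean of $(\im u)^2/|u|^2$ is $(1-r^{-2})/2$.
\end{remark}

The constant in \eqref{depineq} vanishes as $r\to1$. Taking $r-1$ of order $1/|t|$ gains a factor $|t|$ over Duhamel's formula.

\begin{theorem}\label{thcomm}
Let $T$ be a bounded normal operator on a separable Hilbert space, and let $W$ be self-adjoint and Hilbert--Schmidt. Set
\[
H_\theta=e^{\ii\theta}T+e^{-\ii\theta}T^*+W,\qquad J_\theta=\ii(e^{\ii\theta}T-e^{-\ii\theta}T^*).
\]
Then, for every $t\in\R$,
\[
\Av\|[e^{\ii tH_\theta},J_\theta]\|_2^2\leq32\,|t|\,\|T\|\,\|W\|_2^2\,.
\]
\end{theorem}

The next corollary is a limiting case. For matrices it can also be deduced from the proof of Theorem 3.1 in Denisov (2009).

\begin{corollary}\label{line}
Let $A$ and $B$ be commuting bounded self-adjoint operators, and let $W$ be self-adjoint and Hilbert--Schmidt. Then
\[
\int_\R\|[e^{\ii t(A+kB+W)},B]\|_2^2\,dk\leq32\pi\,|t|\,\|B\|\,\|W\|_2^2\,.
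\]
\end{corollary}

In the continuum, Galilean invariance removes the integral over $k$, and we obtain an analogue of Theorem \ref{velocity}.

\begin{theorem}\label{cont}
On $L^2(\R^d)$ let $p=-\ii\nabla$ and $H=p^2+V$, where $V\in L^2\cap L^\infty$ is real. Let $R>0$ and $\Pi=\one(|p|\leq R)$. Then, for $|t|\leq\|V\|_\infty^{-2}$,
\[
\sum_{j=1}^d\|[\Pi e^{\ii tH}\Pi,p_j]\|_2^2\leq C(d,R)\,(1+|t|)\int_{\R^d}V(x)^2dx\,.
\]
\end{theorem}

\section{Examples}\label{secex}

We begin with four applications.

\medskip

1. \textbf{Deterministic potentials.} Remark \ref{remcube} applies to $V(x)=\lambda\cos P(x)$ for any real function $P$. It covers all bounded quasi-periodic, skew-shift and substitution potentials, for every frequency and every phase, with no regularity of the sampling function.

\medskip

2. \textbf{Random fields with long memory or heavy tails.} Let $V=\lambda\omega$ with $\omega$ stationary. If $\E\omega(0)^2\leq1$, then $\sigma^2\leq\lambda^2$ and $\E\sigma_\Lambda^2\leq\lambda^2+|\partial\Lambda|/|\Lambda|$, whatever the covariances are. If instead $\mathbb P(|\omega(0)|>s)\leq s^{-\alpha}$ for all $s>0$, with $0<\alpha<2$, then $\sigma^2\leq2\lambda^\alpha/(2-\alpha)$. The results then hold on the scale $\lambda^{-\alpha}$.

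\medskip

3. \textbf{Dilute scatterers.} In a cube of side $L$, delete a proportion $q\leq1/2$ of the sites, or give them arbitrary potential values, and take $V=0$ elsewhere. Then $\sigma_\Lambda^2\ll q+1/L$. For $L\geq1/q$, most eigenfunctions extend over a length at least of order $1/q$, wherever the scatterers are placed. A grid of deleted hyperplanes attains this order.

\medskip

4. \textbf{The Hatano--Nelson model.} On the torus $(\Z/L\Z)^d$, $L\geq3$, take $T=\sum_jS_j$, $r=e^g$ and $W=V$ with $|V|\leq\lambda$. The angle $\theta$ only twists the boundary conditions. By \eqref{depineq} and \eqref{schur} below, the eigenvalues of $M_\theta$ satisfy
\[
\Av\,L^{-d}\sum_k(\im z_k)^2\geq2d\sinh^2g-g\lambda^2 .
\]
The first term on the right is the value for $V=0$. So no such potential can keep the spectrum real for all $\theta$ once $g>\lambda^2/(2d)$.

\bigskip

The next two examples show what cannot be improved.

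\medskip

5. \textbf{The order $\lambda^{-2}$ is optimal in every dimension.} Let $\omega(1),\omega(2),\dots$ be independent symmetric signs. Fix $\rho\geq1$, put $\lambda=\rho/\sqrt L$, and consider $\Delta+\lambda\omega$ on $\{1,\dots,L\}$. Let $\psi$ be a uniformly chosen normalized eigenvector. By Theorem 1.1 of Rifkind and Vir\'ag (2018), the measure $|\psi|^2$, rescaled to $[0,1]$, converges in law as $L\to\infty$ to the probability measure with density proportional to
\[
s\mapsto f(\tau(s-U)),\qquad f(s)=\exp\big(\mathcal B_s/\sqrt2-|s|/4\big),\qquad\tau=\rho^2/(1-E^2/4).
\]
Here $\mathcal B$ is a two-sided Brownian motion, $U$ is uniform on $[0,1]$, $E$ has the arcsine law on $(-2,2)$, and the three are independent. Since $\tau\geq\rho^2\geq1$, the limiting mass of $\{|s-U|\geq A/\rho^2\}$ is at most
\[
\int_{|s|\geq A}f\ \Big/\ \min\Big(\int_0^{1/2}f,\int_{-1/2}^0f\Big).
\]
As $f$ is a.s. integrable, there is an absolute constant $A$ for which this ratio is less than $1/2$ with probability greater than $1/2$. Hence, for large $L$, the signs can be chosen so that half of the eigenvectors satisfy $m_\ell\geq1/2$ with $\ell=2A\lambda^{-2}$.

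Now take $V(x)=\lambda\sum_j\omega(x_j)$ on $\Lambda=\{1,\dots,L\}^d$, so that $|V|\leq d\lambda$. The tensor products form a basis of eigenfunctions, and a proportion at least $2^{-d}$ of them satisfy $m_\ell\geq2^{-d}$. The side $L=\rho^2\lambda^{-2}$ may be an arbitrarily large multiple of $\ell$.

\medskip

6. \textbf{Exceptional eigenfunctions exist.} For $d=1$ let $\psi(x)=\cos(\pi x/2+\pi/4)e^{-\lambda|x|}$ and $V=-\Delta\psi/\psi$. Then $|V|\leq2\sinh\lambda$ and $H\psi=0$, while $\psi$ is localized at scale $\lambda^{-1}$. So the lower bound $\lambda^{-2}$ can hold only for most eigenfunctions.

\section{Proofs}

\subsection{Preparatory materials}

The first lemma is the classical formula for the logarithmic potential inside an ellipse, in a form convenient for us.

\begin{lemma}\label{ellipse}
For $0\leq q<1$ and $s\in\mathbb C$ with $|s|<R$,
\[
\frac1\pi\int_{|c|\leq R}\log|(c-s)+q(\bar c-\bar s)|\,d^2c=R^2\log R-\frac{R^2}2+\frac{|s|^2+q\re(s^2)}2\,.
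\]
\end{lemma}

\noindent\textbf{Proof.} For $q=0$ this follows from the fact that the mean of $\log|c-s|$ over the circle $|c|=u$ is $\log\max(u,|s|)$. For $q>0$ use polar coordinates centered at $s$, and let $\rho(\phi)$ be the distance from $s$ to the circle $|c|=R$ in the direction $\phi$. The left-hand side exceeds its value at $q=0$ by
\[
\frac1{2\pi}\int_0^{2\pi}\rho(\phi)^2\log|1+qe^{-2\ii\phi}|\,d\phi\,.
\]
The logarithm has period $\pi$, so $\rho(\phi)^2$ may be replaced by $(\rho(\phi)^2+\rho(\phi+\pi)^2)/2$. This equals $R^2+\re(s^2e^{-2\ii\phi})$, because $\rho(\phi)$ and $-\rho(\phi+\pi)$ are the roots of $\rho^2+2\rho\re(se^{-\ii\phi})+|s|^2-R^2$. Since
\[
\log|1+qe^{-2\ii\phi}|=\sum_{k\geq1}(-1)^{k-1}k^{-1}q^k\cos(2k\phi),
\]
the excess is $q\re(s^2)/2$. \hfill$\lozenge$

\medskip

The second lemma handles boundaries and large values of the potential. Its bound does not involve $\|H'\|$.

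\begin{lemma}\label{rank}
Let $H$ and $H'$ be bounded self-adjoint operators. Let $Q$ be an orthogonal projection such that $(H'-H)Q=0$ and $1-Q$ has finite rank $\nu$. Then, with an absolute constant $C$,
\[
\|e^{\ii tH'}-e^{\ii tH}\|_2^2\leq C\nu\,(1+|t|\,\|H\|)\,.
\]
\end{lemma}

\noindent\textbf{Proof.} The operator $B=H'Q-QH=[H,Q]$ has rank at most $2\nu$ and norm at most $\|H\|$, and
\[
D:=e^{\ii tH'}Q-Qe^{\ii tH}=\ii\int_0^te^{\ii(t-s)H'}Be^{\ii sH}ds\,.
\]
Put $\tau=|t|\,\|H\|$ and let $m$ be the smallest integer greater than $e^2\tau$. Let $P$ be the orthogonal projection on the sum of the ranges of $H^kB^*$, $0\leq k<m$. Its rank is at most $2\nu m$, so $\|DP\|_2^2\leq8\nu m$.

We have $BH^k(1-P)=0$ for $k<m$. For $|s|\leq|t|$, the Taylor polynomial of degree $m-1$ approximates $e^{\ii sH}$ in norm within $\tau^m/m!\leq e^{-m}\leq e^{-\tau}$. Therefore
\[
\|D(1-P)\|_2\leq|t|\,\|B\|_2\,e^{-\tau}\leq\sqrt{2\nu}\,\tau e^{-\tau}\leq\sqrt{2\nu}\,.
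\]
Finally $e^{\ii tH'}-e^{\ii tH}=D+e^{\ii tH'}(1-Q)-(1-Q)e^{\ii tH}$, and each of the last two terms has Hilbert--Schmidt norm $\sqrt\nu$. \hfill$\lozenge$

\medskip

We shall also use Schur's triangular form. In a suitable orthonormal basis a matrix $M$ can be written $M=Z+N$, with $Z=\mathrm{diag}(z_k)$ and $N$ strictly upper triangular. Then $\|N\|_2=\dep(M)$. The off-diagonal parts of $\re M$ and $\im M$ are $\re N$ and $\im N$, and
\begin{equation}\label{offdiag}
\|\re N\|_2^2=\|\im N\|_2^2=\tfrac12\dep(M)^2 .
\end{equation}
Consequently
\begin{equation}\label{schur}
\sum_k(\re z_k)^2=\|\re M\|_2^2-\tfrac12\dep(M)^2,\qquad
\sum_k(\im z_k)^2=\|\im M\|_2^2-\tfrac12\dep(M)^2 .
\end{equation}

\subsection{Proof of Theorem \ref{thdep}}

Let $n$ be the order of the matrices. Put $\alpha=r+r^{-1}$, $\beta=r-r^{-1}$ and $T_\theta=e^{\ii\theta}T$. Then
\begin{equation}\label{reim}
\re M_\theta=\alpha\re T_\theta+W,\qquad\im M_\theta=\beta\im T_\theta .
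\end{equation}
Let $\mathcal L$ be the real-linear bijection of $\mathbb C$ given by $\mathcal L(c)=rc+r^{-1}\bar c=\alpha\re c+\ii\beta\im c$.

\medskip

\noindent\textbf{Step 1: A lower bound for determinants.}

For $c\in\mathbb C$ and $\zeta=r^{-1}e^{-\ii\theta}$,
\[
M_\theta-\mathcal L(e^{\ii\theta}c)=\zeta^{-1}\big((T-c)+\zeta W+\zeta^2(T-c)^*\big).
\]
The determinant of the matrix in parentheses is a polynomial in $\zeta$, equal to $\det(T-c)$ at $\zeta=0$. The logarithm of its modulus is subharmonic, so
\begin{equation}\label{jensen}
\Av\log|\det(M_\theta-\mathcal L(e^{\ii\theta}c))|\geq n\log r+\log|\det(T-c)|\,.
\end{equation}

\noindent\textbf{Step 2: Integration over $c$.}

Write the eigenvalues of $M_\theta$ as $z_k=\mathcal L(s_k)$, and let $t_k$ be those of $T$. Choose $R$ larger than all $|t_k|$ and all $|s_k|$, for all $\theta$. We integrate \eqref{jensen} over the disc $|c|\leq R$. The integrand is bounded above, so we may integrate first in $c$ and then replace $e^{\ii\theta}c$ by $c$. With $q=r^{-2}$,
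\[
|z_k-\mathcal L(c)|=r\,|(c-s_k)+q(\bar c-\bar s_k)|\,.
\]
Apply Lemma \ref{ellipse} with this $q$ on the left and with $q=0$ on the right. The terms containing $R$ or $\log r$ cancel, and there remains
\[
\Av\sum_k\big(|s_k|^2+q\re(s_k^2)\big)\geq\sum_k|t_k|^2=\|T\|_2^2\,,
\]
where the equality holds because $T$ is normal. Since $1+q=\alpha/r$ and $1-q=\beta/r$, this reads
\begin{equation}\label{moment}
\Av\sum_k\Big(\frac{(\re z_k)^2}\alpha+\frac{(\im z_k)^2}\beta\Big)\geq r\|T\|_2^2\,.
\end{equation}

\noindent\textbf{Step 3: End of the proof.}

We have $\Av\|\re T_\theta\|_2^2=\Av\|\im T_\theta\|_2^2=\|T\|_2^2/2$ and $\Av\Tr(W\re T_\theta)=0$. By \eqref{reim} and $\alpha+\beta=2r$,
\[
\Av\Big(\frac{\|\re M_\theta\|_2^2}\alpha+\frac{\|\im M_\theta\|_2^2}\beta\Big)=r\|T\|_2^2+\frac{\|W\|_2^2}\alpha\,.
\]
Subtracting \eqref{moment} and using \eqref{schur}, we get
\[
\frac12\Big(\frac1\alpha+\frac1\beta\Big)\Av\dep(M_\theta)^2\leq\frac{\|W\|_2^2}\alpha\,.
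\]
This is \eqref{depineq}, since $2\beta/(\alpha+\beta)=1-r^{-2}$. \hfill$\lozenge$

\subsection{Proof of Theorem \ref{thcomm}}

Put $\tau=|t|\,\|T\|$. Note that $\|J_\theta\|\leq2\|T\|$, and that $\|[e^{\ii tH_\theta},A]\|_2\leq|t|\,\|[H_\theta,A]\|_2$ for every bounded $A$, by Duhamel's formula. Since $T$ is normal, $[H_\theta,J_\theta]=[W,J_\theta]$. Hence $\|[e^{\ii tH_\theta},J_\theta]\|_2^2\leq16\tau^2\|W\|_2^2$, which is enough if $\tau\leq1/2$. From now on $\tau>1/2$.

\medskip

\noindent\textbf{Step 1: Finite dimension.}

Choose $r>1$ such that $\beta/\alpha=1/(2\tau)$, with $\alpha,\beta$ as above. Apply Theorem \ref{thdep} with $\alpha W/2$ in place of $W$. By \eqref{reim}, the resulting matrix satisfies
\[
\re M_\theta=\frac\alpha2H_\theta,\qquad\im M_\theta=-\frac\beta2J_\theta,\qquad
\Av\dep(M_\theta)^2\leq\frac{2\beta}{\alpha+\beta}\,\frac{\alpha^2}4\|W\|_2^2\leq\frac{\alpha\beta}2\|W\|_2^2\,.
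\]
Fix $\theta$, and let $H^\circ$ and $J^\circ$ be the diagonal parts of $H_\theta$ and $J_\theta$ in a Schur basis of $M_\theta$. They commute, $\|J^\circ\|\leq2\|T\|$, and by \eqref{offdiag}
\[
\|H_\theta-H^\circ\|_2=\frac{\sqrt2}\alpha\dep(M_\theta),\qquad
\|J_\theta-J^\circ\|_2=\frac{\sqrt2}\beta\dep(M_\theta).
\]
It follows that
\begin{align*}
\|[e^{\ii tH_\theta},J_\theta]\|_2&\leq2\|J_\theta-J^\circ\|_2+|t|\,\|[H_\theta-H^\circ,J^\circ]\|_2\\
&\leq\sqrt2\Big(\frac2\beta+\frac{4\tau}\alpha\Big)\dep(M_\theta)=\frac{8\sqrt2\,\tau}\alpha\dep(M_\theta).
\end{align*}
Squaring and averaging gives the bound $64\tau^2(\beta/\alpha)\|W\|_2^2=32\tau\|W\|_2^2$.

\medskip

\noindent\textbf{Step 2: The general case.}

By the spectral theorem there are normal operators $T_m$ with finite spectrum, and self-adjoint operators $W_m$ of finite rank, which converge in norm to $T$ and $W$ and satisfy $\|T_m\|\leq\|T\|$ and $\|W_m\|_2\leq\|W\|_2$. The images of the range of $W_m$ under the spectral projections of $T_m$ span a finite-dimensional space, which reduces $T_m$ and $W_m$. On its orthogonal complement $W_m=0$ and the commutator vanishes. So Step 1 applies to $(T_m,W_m)$.

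For each $\theta$ the commutators converge in operator norm. We conclude by the lower semicontinuity of $\|\cdot\|_2$ and Fatou's lemma. \hfill$\lozenge$

\subsection{Proofs of Corollary \ref{line} and Theorem \ref{cont}}

For the corollary, apply Theorem \ref{thcomm} to $T=(A-\ii\rho B)/2$ with $\rho>0$. Then $H_\theta=A\cos\theta+\rho B\sin\theta+W$ and $J_\theta=-A\sin\theta+\rho B\cos\theta$. The substitution $\theta=k/\rho$ gives
\[
\int_{-\pi\rho}^{\pi\rho}\|[e^{\ii tH_{k/\rho}},\rho^{-1}J_{k/\rho}]\|_2^2\,dk\leq32\pi|t|\,(\|B\|+\rho^{-1}\|A\|)\,\|W\|_2^2\,.
\]
Let $\rho\to\infty$ and use lower semicontinuity and Fatou's lemma again. \hfill$\lozenge$

\medskip

We turn to Theorem \ref{cont}. Here $C$ denotes constants depending on $d$ and $R$. If $P$ is the indicator of a ball of radius at most $R+3$ in the variable $p$, then $\|VP\|_2^2\leq C\int V^2$. Fix $j$, and for $k\in[0,1]$ set
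\[
P_k=\one(|p-ke_j|\leq R+3),\qquad H^{(k)}=p^2+P_kVP_k .
\]
Conjugation by $e^{\ii kx_j}$ transforms $H^{(k)}$, $P_k$ and $p_j$ into $p^2+2kp_j+k^2+P_0VP_0$, $P_0$ and $p_j+k$. We apply Corollary \ref{line} on the range of $P_0$, with $A=p^2$, $B=2p_j$ and $W=P_0VP_0$. It provides some $k\in[0,1]$ such that
\begin{equation}\label{onek}
\|[e^{\ii tH^{(k)}}P_k,p_j]\|_2^2\leq C|t|\int V^2 .
\end{equation}

To compare $H^{(k)}$ with $H$ we use an inequality of Davis and Kahan (1970). Let $A_1,A_2$ be self-adjoint and bounded below, with bounded difference, and let $F=\one(A_1\leq u)$ and $G=\one(A_2>u+1)$. Then
\[
FG=\int_0^\infty e^{sA_1}F(A_2-A_1)Ge^{-sA_2}ds\,,
\]
so the norm of $FG$ is at most that of $F(A_2-A_1)$, both for $\|\cdot\|$ and for $\|\cdot\|_2$. Put $\Phi=\one(H\leq R^2+1)$. Since $1-P_k\leq\one(p^2>R^2+2)$, we obtain
\[
\|\Pi(1-\Phi)\|_2\leq\|\Pi V\|_2,\qquad\|\Phi(1-P_k)\|\leq\|V\|_\infty .
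\]
Moreover $P_k$ commutes with $H^{(k)}$, and $(H-H^{(k)})P_k=(1-P_k)VP_k$. Duhamel's formula then gives
\[
\|\Phi(e^{\ii tH}-e^{\ii tH^{(k)}})P_k\|_2\leq|t|\,\|V\|_\infty\|VP_k\|_2\,.
\]
As $\Pi\leq P_k$, inserting $\Phi+(1-\Phi)$ yields
\[
\|\Pi(e^{\ii tH}-e^{\ii tH^{(k)}})\Pi\|_2^2\leq C(1+t^2\|V\|_\infty^2)\int V^2\leq C(1+|t|)\int V^2 .
\]
Together with \eqref{onek} and $\|p_j\Pi\|\leq R$, this proves the theorem. \hfill$\lozenge$

\subsection{Proof of Theorem \ref{velocity}}

For $\epsilon\in\{-1,1\}^d$, the operator $T=\sum_jS_j^{\epsilon_j}$ is normal, $\|T\|=d$ and $T+T^*=\Delta$. We take $W=V$. The unitary operator $G_\theta=\exp(-\ii\theta\sum_j\epsilon_jX_j)$ commutes with $V$ and satisfies $G_\theta TG_\theta^*=e^{\ii\theta}T$. Hence
\[
H_\theta=G_\theta HG_\theta^*,\qquad J_\theta=G_\theta\Big(\sum_j\epsilon_jv_j\Big)G_\theta^* .
\]
The norm in Theorem \ref{thcomm} is therefore independent of $\theta$, and
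\[
\Big\|\sum_j\epsilon_j(v_j(t)-v_j)\Big\|_2^2\leq32\,d\,|t|\sum_xV(x)^2 .
\]
Averaging over $\epsilon$ removes the cross terms and proves \eqref{vel1}.

Now let $V_0\in\ell^2(\Z^d)$ be real with $|V_0|\leq1$, and let $\Gamma\subset\Z^d$ be finite. Let $H'$ be a bounded self-adjoint operator with $(H'-\Delta-V_0)\one_{\Gamma^c}=0$. We have
\[
\|[e^{\ii tH'},v_j]\|_2\leq\|[e^{\ii t(\Delta+V_0)},v_j]\|_2+4\|e^{\ii tH'}-e^{\ii t(\Delta+V_0)}\|_2
\]
and $\|\Delta+V_0\|\leq2d+1$. By \eqref{vel1} and Lemma \ref{rank},
\begin{equation}\label{general}
\sum_j\|e^{\ii tH'}v_je^{-\ii tH'}-v_j\|_2^2\ll(1+|t|)\big(\|V_0\|_2^2+|\Gamma|\big).
\end{equation}
The choice $H'=H$, $V_0=V\one(|V|\leq1)$ and $\Gamma=\{|V|>1\}$ gives \eqref{vel2}. \hfill$\lozenge$

\subsection{Proof of Corollary \ref{stat}}

Fix $s\in[0,t]$. For $A\subset\Z^d$, let $D_j^A$ be the operator $v_j(s)-v_j$ for the potential $V\one_A$, and put $h(A)=\E\sum_j\|D_j^A\delta_0\|^2$.

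Suppose that $\one_{A_m}\to1$ pointwise. Then $\Delta+V\one_{A_m}\to H$ on finitely supported functions, which form a common core. So the propagators converge strongly, and $h(A_m)\to h(\Z^d)$ by bounded convergence.

Let $\Lambda_L=\{-L,\dots,L\}^d$. By stationarity and \eqref{vel2},
\[
\sum_{x\in\Lambda_L}h(\Lambda_L-x)=\E\sum_j\sum_{x\in\Lambda_L}\|D_j^{\Lambda_L}\delta_x\|^2\ll\sigma^2t\,|\Lambda_L|\,.
\]
By the preceding paragraph, $h(\Lambda_L-x)\to h(\Z^d)$ uniformly over $|x|_\infty\leq L/2$. Thus $h(\Z^d)\ll\sigma^2t$.

The operator $\E\sum_j(v_j(s)-v_j)^2$ commutes with translations. It is therefore a nonnegative Fourier multiplier, and its mean is $h(\Z^d)$. Hence
\[
\E\sum_j\|(v_j(s)-v_j)\varphi\|^2\ll\sigma^2t\,\sup|\widehat\varphi|^2 .
\]
Since $(X_j(t)-X_j)\varphi=\int_0^tv_j(s)\varphi\,ds$, Jensen's inequality gives \eqref{ball}. The last assertion follows from the triangle inequality, because $X_j\delta_0=0$ and $\|v_j\delta_0\|^2=2$. \hfill$\lozenge$

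\subsection{Proof of Theorem \ref{main}}

We first show that the velocity is almost conserved on most eigenfunctions. A positive commutator argument, of the kind used by Mourre (1981), then shows that these eigenfunctions cannot be localized.

\medskip

\noindent\textbf{Step 1: The error attached to an eigenfunction.}

We may assume that $V=0$ outside $\Lambda$. Let $H'$ be the operator on $\ell^2(\Z^d)$ obtained from $H$ by deleting the edges that join $\Lambda$ to its complement. The $\psi_n$, extended by zero, are orthonormal eigenfunctions of $H'$. Set
\[
V_0=V\one(|V|\leq1),\qquad\Gamma=\partial\Lambda\cup\{|V|>1\},\qquad K=\sigma_\Lambda^2|\Lambda|\,.
\]
Then $(H'-\Delta-V_0)\one_{\Gamma^c}=0$ and $\|V_0\|_2^2+|\Gamma|\leq K$.

At most $|\Gamma|$ indices satisfy $|E_n|>2d+1$. Otherwise some unit vector $\varphi$ in the span of their eigenfunctions would vanish on $\Gamma$, and we would have $2d+1<\|H'\varphi\|=\|(\Delta+V_0)\varphi\|$, which is impossible. These indices contribute at most $\sigma_\Lambda^2$ to \eqref{bulk}, and we discard them.

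Outside $\Gamma$ we have $(\Delta-E_n)\psi_n=-V_0\psi_n$. So, for the remaining indices,
\begin{equation}\label{bn}
\|(\Delta-E_n)\psi_n\|\leq b_n:=\|V_0\psi_n\|+\|\one_\Gamma\Delta\psi_n\|+(2d+1)\|\one_\Gamma\psi_n\|\,.
\end{equation}
Define
\[
v_j'(t)=e^{\ii tH'}v_je^{-\ii tH'},\qquad u_j=\frac1\ell\int_0^\ell v_j'(t)\,dt,
\]
and
\[
\varepsilon_n=b_n+\sum_j\big(\|(v_j'(\ell)-v_j)\psi_n\|+\|(u_j-v_j)\psi_n\|\big).
\]
For any operator $A$ we have $\sum_n\|A\psi_n\|^2\leq\|A\|_2^2$. Together with \eqref{general}, this gives
\begin{equation}\label{sums}
\sum_nb_n^2\ll K,\qquad\sum_n\varepsilon_n^2\ll K\ell\,.
\end{equation}

\noindent\textbf{Step 2: A positive commutator.}

Fix $n$, $j$ and $y\in\Z^d$, and write $\psi=\psi_n$. Let $w_j$ and $a_j$ be the operators of multiplication by
\[
w_j(x)=e^{-|x_j-y_j|/\ell},\qquad a_j(x)=\sum_{k<x_j}e^{-|k-y_j|/\ell}.
\]
Then $\|a_j\|\leq3\ell$ and $a_j(x+e_j)-a_j(x)=w_j(x)$. The operator $B=\ii[H',a_j]$ is self-adjoint, with $\|B\|\leq2$. Moreover
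\[
\ii[\Delta,a_j]=w_jv_j+\ii\big(w_j-w_j(\cdot-e_j)\big)S_j^*,
\]
and the last term has norm at most $1/\ell$. The deleted edges contribute $\|(B-\ii[\Delta,a_j])\psi\|\leq2\|\one_\Gamma\psi\|$. Therefore
\begin{equation}\label{B}
\|B\psi-w_jv_j\psi\|\ll\varepsilon_n+1/\ell\,.
\end{equation}
Since $\psi$ is an eigenfunction and $\ii[H',u_j]=(v_j'(\ell)-v_j)/\ell$,
\[
0=\langle\psi,\ii[H',a_ju_j]\psi\rangle=\langle B\psi,u_j\psi\rangle+\ell^{-1}\langle a_j\psi,(v_j'(\ell)-v_j)\psi\rangle\,.
\]
Hence $|\langle B\psi,u_j\psi\rangle|\leq3\varepsilon_n$, and then $|\langle B\psi,v_j\psi\rangle|\leq5\varepsilon_n$. By \eqref{B},
\begin{equation}\label{local}
\langle w_jv_j\psi,v_j\psi\rangle\ll\varepsilon_n+1/\ell\,.
\end{equation}

\noindent\textbf{Step 3: Proof of \eqref{bulk}.}

Let $\chi=w_1\cdots w_d$ and $\varphi=\chi\psi$. We have $\chi^2\leq w_j$ and $\|[S_j,\chi]\|\leq1/\ell$. So \eqref{bn} and \eqref{local} imply
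\begin{equation}\label{phi}
\|(\Delta-E_n)\varphi\|+\sum_j\|v_j\varphi\|^2\ll\varepsilon_n+1/\ell\,.
\end{equation}
For every $p$,
\[
\dist(e(p),\mathcal C)\leq2\sum_j(1-|\cos p_j|)\leq\sum_j(2\sin p_j)^2 .
\]
Assume that $\dist(E_n,\mathcal C)\geq\kappa$. Then $\kappa\leq|e(p)-E_n|+\sum_j(2\sin p_j)^2$. Integrating against $|\widehat\varphi|^2$ and using $\|\varphi\|\leq1$, we see that the left-hand side of \eqref{phi} is at least $\kappa\|\varphi\|^2$.

Now $\chi(x)\geq e^{-d}$ for $|x-y|_\infty\leq\ell$, and $\varepsilon_n$ does not depend on $y$. Thus
\[
\kappa\,m_\ell(\psi_n)\leq C_0(\varepsilon_n+1/\ell),
\]
with $C_0\geq1$ depending only on $d$. If $\ell\geq2C_0/(\kappa\gamma)$, the inequality $m_\ell(\psi_n)\geq\gamma$ forces $\varepsilon_n\geq\kappa\gamma/(2C_0)$. By \eqref{sums}, the number of such indices is $\ll(\kappa\gamma)^{-2}K\ell$. For arbitrary $\ell\geq1$, we apply this bound at the larger scale $2C_0\ell/(\kappa\gamma)$ and use that $m_\ell$ is nondecreasing in $\ell$. This proves \eqref{bulk}.

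\medskip

\noindent\textbf{Step 4: Proof of \eqref{all}.}

Let $P$ be the Fourier projection on $\{p:\dist(e(p),\mathcal C)\leq2\kappa\}$. This set has measure $\ll\sqrt\kappa$, as one sees by integrating first in $p_1$. Hence $\sum_n\|P\psi_n\|^2\leq\Tr(\one_\Lambda P)\ll\sqrt\kappa\,|\Lambda|$.

If $\dist(E_n,\mathcal C)<\kappa$, then $|E_n|\leq2d+1$, and \eqref{bn} gives $\|(1-P)\psi_n\|\leq b_n/\kappa$. Summing the identity $1=\|P\psi_n\|^2+\|(1-P)\psi_n\|^2$ over these indices, we get
\[
\#\{n:\dist(E_n,\mathcal C)<\kappa\}\ll\sqrt\kappa\,|\Lambda|+\kappa^{-2}K\,.
\]
Put $\xi=\gamma^{-3}\sigma_\Lambda^2\ell$. By \eqref{bulk}, the left-hand side of \eqref{all} is $\ll\sqrt\kappa+\kappa^{-3}\xi$ for every $\kappa\in(0,1]$. If $\xi\leq1$ we take $\kappa=\xi^{2/7}$, and if $\xi>1$ there is nothing to prove. \hfill$\lozenge$

\end{document}
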